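\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\V}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Heat traces and commensurability]{Heat traces and commensurability of locally symmetric spaces of higher rank}
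\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1$ and $X_2$ be compact, irreducible, locally symmetric spaces of non-compact type, with $X_1$ of rank at least two. Suppose that the Bochner-Laplace operators of two homogeneous vector bundles over them have the same heat trace. We prove that the universal covers are isometric, and that $X_1$ and $X_2$ are commensurable unless their type is $A_n$ with $n\geq2$, $D_{2n+1}$, or $E_6$. For the Laplace-Beltrami operator and absolutely simple groups, Prasad and Rapinchuk derived this from Schanuel's conjecture. Our proof is unconditional. It uses the Pila-Wilkie counting theorem and Ax's theorem in place of the conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected, real, semisimple Lie group with trivial center and without compact factors, $K$ a maximal compact subgroup, and $\Gamma\subset G$ an irreducible, torsion-free, uniform lattice. Each unitary representation $\sigma$ of $K$ gives rise to a homogeneous vector bundle over $X=\Gamma\backslash G/K$, and to a Bochner-Laplace operator $\Delta_\sigma$. We prove that in rank at least two the heat trace $\tr e^{-t\Delta_\sigma}$ of any one of these operators determines the symmetric space $G/K$, the field of definition of $\Gamma$, and, outside three families of Cartan types, the commensurability class of $X$.

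The short-time expansion of heat traces goes back to Minakshisundaram and Pleijel \cite{MP}. For homogeneous bundles it was studied by Miatello \cite{Mi} in rank one, and by Paniagua-Taboada and Ramacher \cite{PTR} in arbitrary rank. Its coefficients depend on $\Gamma$ only through the volume of $X$, and one would like to know what the whole heat trace says about $\Gamma$. By the examples of Vign\'eras \cite{Vi} and Sunada \cite{Su} it does not determine $X$, but the isospectral manifolds they constructed are commensurable. Isospectrality was shown to imply commensurability for arithmetic hyperbolic surfaces by Reid \cite{Re}, and for arithmetic hyperbolic $3$-manifolds by Chinburg, Hamilton, Long and Reid \cite{CHLR}. In contrast, Lubotzky, Samuels and Vishne \cite{LSV} found isospectral, non-commensurable quotients of type $A_n$ for $n\geq 2$. The general picture for arithmetic lattices in absolutely simple groups is due to Prasad and Rapinchuk \cite{PR09}, with complements in \cite{PR10,Ga,GR,Ye}. In rank one their results are unconditional. In higher rank they depend on Schanuel's conjecture, because the square of the length of a closed geodesic is then a quadratic form in several logarithms of algebraic numbers. Bhagwat, Pisolkar and Rajan \cite{BPR} avoided the conjecture under the stronger hypothesis that the representations $L^2(\Gamma_i\backslash G)$ are equivalent. To our knowledge, no unconditional proof starting from the Laplace spectrum was available.

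To describe the results, let $X_i=\Gamma_i\backslash G_i/K_i$, $i=1,2$, be two spaces as above, with arbitrary invariant metrics. An arithmetic lattice $\Gamma_i$ comes from an adjoint $\Q$-simple group $\bG_i=\Res_{k_i/\Q}\bG_i'$, where $\bG_i'$ is absolutely simple over a number field $k_i$. We call the Cartan type of $\bG'_i$ the \emph{type} of $X_i$. Suppose that $X_1$ has rank at least two, and that
\[
\tr e^{-t\Delta_{\sigma_1}}=\tr e^{-t\Delta_{\sigma_2}},\qquad t>0,
\]
for some non-zero $\sigma_1,\sigma_2$. Theorem \ref{thm:heat} states that both lattices are arithmetic, and that the following conclusions hold.
\begin{itemize}
\item[(C1)] The universal covers of $X_1$ and $X_2$ are isometric.
\item[(C2)] $\bG_2$ is an inner form of $\bG_1$, and the two groups have the same Tits index over every completion of $\Q$. In particular, $k_1\simeq k_2$, and the types agree.
\item[(C3)] If the type is not $A_n$ $(n\geq2)$, $D_{2n+1}$ $(n\geq 2)$, or $E_6$, then $\bG_1\simeq\bG_2$ over $\Q$, and $X_1$, $X_2$ have isometric finite covers.
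\end{itemize}
Besides being unconditional, this covers complex groups, irreducible lattices in products, and non-trivial bundles. Theorem \ref{thm:length} draws the same conclusions for arithmetic spaces of finite volume with equal scalar curvature and equal sets of lengths of closed geodesics.

Schanuel's conjecture would turn each single equality of lengths into a multiplicative relation between eigenvalues. We do this for almost all equalities at once. An equality of lengths is an algebraic point on a fixed hypersurface
\[
\{(a,b):\ |\log a|_1=|\log b|_2\},
\]
which is definable in an o-minimal structure, and equal spectra produce exponentially many such points. The theorem of Pila and Wilkie \cite{PW} places them on few semialgebraic pieces, and Ax's theorem \cite{Ax} places each piece in a coset of a subtorus. Galois theory then shows that a coset through two of our points is the graph of a rational isometry. The same argument, applied with $X_1=X_2$, shows that the holonomies of closed geodesics of a generic length cannot cancel in the trace formula. This is what allows us to treat vector bundles.

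Combining point counting with functional transcendence is the strategy of Pila and Zannier \cite{PZ}. The use of generic tori, the isogenies between them, and the passage from local ranks to the Hasse principle follow Prasad and Rapinchuk \cite{PR03,PR09}, and Garibaldi \cite{Ga} for type $D_{2n}$. We give these arguments in full, since we control only some elements of $\Gamma_i$, so that the theorems of \cite{PR09} on weakly commensurable groups cannot be quoted.

Section 2 relates heat traces to closed geodesics, and Section 3 constructs large families of generic elements. The transcendence argument occupies Section 4. In Section 5 we compare the groups $\bG_1$ and $\bG_2$, and Section 6 contains the proof of the main theorem.

\section{Heat traces and closed geodesics}

Let $G$ and $K$ be as above, and let $\Gamma\subset G$ be an irreducible, torsion-free lattice, which need not be uniform unless we say so. Put $\widetilde X=G/K$, $X=\Gamma\backslash\widetilde X$, and $n=\dim X$. Write $G=\prod_vG_v$ as a product of simple groups. An invariant metric on $\widetilde X$ is given on the $v$-th factor by $\kappa_v>0$ times the Killing form. The Ricci tensor is $-1/2$ times the Killing form, so that the scalar curvature is
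\begin{equation}\label{eq:scal}
s(X)=-\frac12\sum_v\frac{d_v}{\kappa_v},
\end{equation}
where $d_v$ is the dimension of the symmetric space of $G_v$.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, and $\fa\subset\mathfrak p$ a maximal abelian subspace with the norm given by the metric. We use the simple restricted roots $\alpha_1,\dots,\alpha_r$ as coordinates on $\fa$. Subspaces and linear maps are called \emph{rational} if they are defined over $\Q$ in these coordinates. A semisimple element $\gamma\in G$ is conjugate to $k_\gamma\exp\lambda(\gamma)$, where $\lambda(\gamma)$ lies in the closed positive chamber of $\fa$, and $k_\gamma\in K$ centralizes $\lambda(\gamma)$. The absolute values of the eigenvalues of $\Ad\gamma$ are $1$ and the numbers $e^{\alpha(\lambda(\gamma))}$, where $\alpha$ runs through the restricted roots. Put $\ell(\gamma)=|\lambda(\gamma)|$. The set of lengths of closed geodesics of $X$ is
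\[
L(X)=\{\ell(\gamma):\ \gamma\in\Gamma \text{ semisimple},\ \gamma\neq1\}.
\]

Assume for the rest of this section that $X$ is compact. Let $(\sigma,V_\sigma)$ be a non-zero, finite-dimensional, unitary representation of $K$. Let $\nabla$ be the canonical connection on $\Gamma\backslash(G\times V_\sigma)/K$, and $\Delta_\sigma=\nabla^*\nabla$. The holonomy along a closed geodesic in the class of $\gamma$ is conjugate to $\sigma(k_\gamma)^{\pm1}$. As $t\to0$ one has \cite{Gi}
\begin{equation}\label{eq:heat}
\tr e^{-t\Delta_\sigma}=\frac{\dim\sigma\cdot\vol X}{(4\pi t)^{n/2}}\Big(1+\frac{s(X)}6\,t+O(t^2)\Big).
\end{equation}
Thus the heat trace determines $n$ and $s(X)$. It also determines the eigenvalues of $\Delta_\sigma$ with their multiplicities, and hence the distribution $w_\sigma(t)=\tr\cos(t\sqrt{\Delta_\sigma})$. The following lemma is a form of the trace formulas of \cite{DG,DKV}.

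\begin{lemma}\label{lem:wave}
The singular support of $w_\sigma$ in $(0,\infty)$ is contained in $L(X)$. It contains $\ell\in L(X)$ if $\operatorname{Re}\tr\sigma(k_\gamma)>0$ for all $\gamma\in\Gamma$ with $\ell(\gamma)=\ell$.
\end{lemma}

\begin{proof}
Put $\chi^a(s)=s_+^a/\Gamma(a+1)$, continued analytically in $a$, so that $\chi^a*\chi^b=\chi^{a+b+1}$. Since $\widetilde X$ has no conjugate points, Hadamard's construction \cite{Be,BGP} applies for all $t>0$. It gives the expansion
\[
t\sum_{j\geq0}u_j(x,y)\,\chi^{j-(n+1)/2}\big(t^2-d(x,y)^2\big)
\]
of the wave kernel on $\widetilde X$, with remainders of arbitrarily high regularity. The $u_j$ are smooth, and $u_0$ is a positive multiple of parallel transport. By finite propagation speed, $w_\sigma$ is a locally finite sum over the conjugacy classes of $\Gamma$. The term of $\gamma$ is the integral over $\Gamma_\gamma\backslash\widetilde X$ of the trace of this kernel at $(x,\gamma x)$, where $\Gamma_\gamma$ is the centralizer. The term of $\gamma=1$ is smooth for $t>0$.

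Let $\gamma\neq1$. The function $q_\gamma(x)=d(x,\gamma x)^2$ is proper on $\Gamma_\gamma\backslash\widetilde X$. Its critical set is the compact manifold $N_\gamma$ where it takes its minimum $\ell(\gamma)^2$, and its Hessian is positive definite transversally to $N_\gamma$; see \cite{Do,DKV}. Let $n_\gamma=\dim N_\gamma$. By the Morse-Bott lemma, the push-forward of $\tr u_j(x,\gamma x)\,dx$ under $q_\gamma$ has the form
\[
g_j(s)\,\chi^{(n-n_\gamma)/2-1}\big(s-\ell(\gamma)^2\big)
\]
with $g_j$ smooth, and $\operatorname{Re}g_0(\ell(\gamma)^2)$ is a positive multiple of $\operatorname{Re}\tr\sigma(k_\gamma)$. Hence the term of $\gamma$ is smooth for $0<t\neq\ell(\gamma)$. Near $t=\ell(\gamma)$ it has an expansion
\[
t\sum_{j\geq0}b_j(\gamma)\,\chi^{j-(n_\gamma+1)/2}\big(t^2-\ell(\gamma)^2\big),
\]
where $\operatorname{Re}b_0(\gamma)$ is a positive multiple of $\operatorname{Re}\tr\sigma(k_\gamma)$. The first assertion follows. Under the hypothesis of the second, the sum over the finitely many classes of length $\ell$ has a non-zero coefficient at the smallest exponent which occurs. No $\chi^a$ is smooth at $0$, and the regularity of $\chi^a$ increases strictly with $a$, so that this sum is singular at $\ell$.
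\end{proof}

\section{Generic elements of arithmetic lattices}

In this section $\Gamma$ is arithmetic. By Margulis's theorem this is automatic if $r\geq2$. There is then an adjoint $\Q$-simple group $\bG$ with $\bG(\R)^0=G\times G_c$, where $G_c$ is compact, such that the projection to $G$ identifies an arithmetic subgroup of $\bG(\Q)$ with $\Gamma$; see \cite[Chapter IX]{Ma}. We regard $\Gamma$ as a subgroup of $\bG(\Q)$, and let $\Ad$ denote the adjoint representation of $\bG$. Subgroups of finite index in $\Gamma$ are Zariski dense in $\bG$.

Fix $\Qb\subset\C$, put $D=\dim\bG$, and let $h$ be the absolute logarithmic Weil height. The group $\Ad\Gamma$ preserves a lattice, and its eigenvalues on the Lie algebra of $G_c$ have absolute value $1$. Therefore every eigenvalue $u$ of $\Ad\gamma$, for semisimple $\gamma\in\Gamma$, is an algebraic unit with
\begin{equation}\label{eq:height}
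[\Q(u):\Q]\leq D,\qquad h(u)\leq C\ell(\gamma).
\end{equation}

The group $\Qb^\times$ modulo roots of unity is a $\Q$-vector space with an action of $\Gal(\Qb/\Q)$. For semisimple $\gamma\in\Gamma$ let $\Lambda(\gamma)$ be the subspace spanned by the eigenvalues of $\Ad\gamma$. It is stable under the Galois group. We denote the vectors fixed by complex conjugation by a superscript $+$. The projection onto them is $u\mapsto|u|$, so that
\begin{equation}\label{eq:plus}
\Lambda(\gamma)^+\ \text{ is spanned by }\ e^{\alpha_1(\lambda(\gamma))},\dots,e^{\alpha_r(\lambda(\gamma))}.
\end{equation}

For a maximal $\Q$-torus $T\subset\bG$, let $V(T)$ be its character group tensored with $\Q$. If $\gamma\in T(\Q)$, evaluation at $\gamma$ is a surjection of Galois modules $V(T)\to\Lambda(\gamma)$. If $\bG$ splits over a number field $F\subset\Qb$, then $\Gal(\Qb/F)$ acts on $V(T)$ through a subgroup of the absolute Weyl group $W$. Fix such an $F$, and a finite set of primes $\V$.

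\begin{definition}
A regular semisimple element $\gamma\in\Gamma$, lying in the maximal torus $T$, is called \emph{$(F,\V)$-generic}, or simply generic, if
\begin{itemize}
\item[(G1)] $\alpha_j(\lambda(\gamma))>0$ for $j=1,\dots,r$;
\item[(G2)] the image of $\Gal(\Qb/F)$ in $\mathrm{GL}(V(T))$ is all of $W$;
\item[(G3)] $T$ contains a maximal $\Q_p$-split torus of $\bG$ for every $p\in\V$.
\end{itemize}
\end{definition}

Elements satisfying (G1) are called \emph{loxodromic}. Condition (G1) implies that $T$ contains a maximal $\R$-split torus of $\bG$.

\begin{lemma}\label{lem:generic}
Let $\gamma$ be generic. Then $V(T)\to\Lambda(\gamma)$ is an isomorphism of irreducible Galois modules, and the numbers in \eqref{eq:plus} form a basis of $\Lambda(\gamma)^+$. All powers $\gamma^j$, $j\geq1$, are generic, and $\Lambda(\gamma^j)=\Lambda(\gamma)$.
\end{lemma}

\begin{proof}
The spans of the irreducible components of the root system are pairwise non-isomorphic, irreducible $W$-modules. The Galois group permutes them transitively, because $\bG$ is $\Q$-simple. So $V(T)$ is irreducible by (G2). The evaluation map is non-zero by (G1), and therefore bijective. In particular $\dim\Lambda(\gamma)^+=\dim V(T)^+=r$. Moreover, no root of $T$ takes a root of unity as its value at $\gamma$, so that the powers of $\gamma$ are regular.
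\end{proof}

\begin{proposition}\label{prop:many}
There is a $\delta>0$ such that for all large $\tau$ the group $\Gamma$ contains a set of at least $e^{\delta\tau}$ generic elements $\gamma$ with $\ell(\gamma)\leq\tau$ for which the spaces $\Lambda(\gamma)$ are pairwise distinct.
\end{proposition}

\begin{proof}
We first secure (G2) and (G3) on a coset, as in \cite{PR03}. For $p\in\V$ choose a maximal $\Q_p$-torus $T_p$ containing a maximal split torus. For each $w\in W$ choose a further prime $p$, different for different $w$, with an embedding $F\to\Q_p$. The group $\bG$ splits over $\Q_p$, and therefore has an unramified maximal torus $T_p$ on which Frobenius acts by $w$. For each of these finitely many primes, the conjugates of the regular elements of $T_p(\Q_p)$ form an open set $\mathcal U_p\subset\bG(\Q_p)$ with $1$ in its closure. By strong approximation for the simply connected cover \cite[Theorem 7.12]{PlR}, the closure of $\Gamma$ in $\prod_p\bG(\Q_p)$ is open. Hence $\prod_p\mathcal U_p$ contains a coset $\gamma_0\Gamma'$, where $\gamma_0\in\Gamma$ and $\Gamma'\subset\Gamma$ is a normal subgroup of finite index. The elements of this coset are regular semisimple and satisfy (G3). They satisfy (G2) as well, since a subgroup of $W$ which meets every conjugacy class equals $W$.

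Next we secure (G1). Choose a loxodromic element $g_0\in\Gamma'$ \cite{Pr}. Let $P\subset G$ be a minimal parabolic subgroup, and give $G/P$ a Riemannian metric. The element $g_0$ has an attracting fixed point $b\in G/P$, whose basin $\mathcal B$ is Zariski open. The powers $g_0^j$ converge to the constant map $b$ locally uniformly on $\mathcal B$, together with their derivatives. Let $B\subset\mathcal B$ be a small, closed, convex ball centered at $b$, and put
\[
\cO=\{g\in G:\ gB\subset B,\ \|dg\|\leq 1/2\text{ on }B\}.
\]
This is a semigroup. Each $g\in\cO$ has a fixed point in $B$ at which its derivative is contracting, and is therefore loxodromic. If $gb\in\mathcal B$, then $g_0^jgg_0^j\in\cO$ for all large $j$. The Zariski closure of these elements contains $g$, because the closure of $\{g_0^j:j\geq j_0\}$ is a group. It follows that $\cO\cap\Gamma'$ and $\cO\cap\gamma_0\Gamma'$ are Zariski dense in $\bG$. In particular, $\cO\cap\Gamma'$ contains two elements with different fixed points in $B$. Suitable powers $x,y$ of them satisfy $xB\cap yB=\emptyset$, so that the $2^N$ words of length $N$ in $x,y$ are distinct.

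The linear span of $\Ad\bG(\Q)$ is a semisimple algebra, so that the trace form is non-degenerate on it. By Zariski density it has a basis $\Ad g_1,\dots,\Ad g_\nu$ with $g_i\in\cO\cap\gamma_0\Gamma'$. For a word $z$ of length $N$ the elements $zg_i$ lie in $\cO\cap\gamma_0\Gamma'$. They are therefore generic, and $\ell(zg_i)\leq CN$. Since $z$ is determined by the $\nu$ numbers $\tr\Ad(zg_i)$, these elements have at least $2^{N/\nu}$ different traces altogether.

It remains to bound the number of traces which belong to one space $\Lambda$. The height $h$ extends to a seminorm on $\Lambda\otimes\R$, a space of dimension at most $D$. By Northcott's theorem, distinct classes in $\Lambda$ which are represented by numbers of degree at most $D$ have distance at least $c(D)>0$. Each class has boundedly many such representatives. By \eqref{eq:height} and a comparison of volumes, only $O(N^D)$ eigenvalues, and hence only $O(N^{D^2})$ traces, can occur for a given $\Lambda$. The constants do not depend on $\Lambda$. So there are at least $c\,2^{N/\nu}N^{-D^2}$ different spaces $\Lambda(zg_i)$, and the proposition follows.
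\end{proof}

\section{Coincidences of lengths and algebraic points}

We shall use three results. In what follows, definable means definable with parameters in the o-minimal structure $\R_{\mathrm{an},\exp}$.

The first is the Pila-Wilkie theorem \cite{PW}, in Pila's version for algebraic points and blocks; see \cite{Pi09} and \cite[Theorem 3.6]{Pi11}. Let $Z\subset\R^N$ be definable, $d\geq1$, and $\eps>0$. Then there are finitely many definable families of subsets of $Z$, whose members are called blocks, with the following property. For $H\geq1$, the points of $Z$ whose coordinates have degree at most $d$ and height $h\leq H$ lie in $O(e^{\eps H})$ blocks. Of the definition of a block we need only that it has the form $\phi(A_0)$, where $A_0$ is a relatively open subset of a semialgebraic set $A$, and $\phi$ is a semialgebraic map on $A$.

The second is analytic cell decomposition \cite{DM}. It implies that the members of a definable family are unions of boundedly many connected, real-analytic submanifolds.

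The third is Ax's theorem \cite[Theorem 3]{Ax}. Let $x_1,\dots,x_k$ be analytic functions on a connected analytic manifold which are linearly independent over $\Q$ modulo constants, and let $\varrho$ be the generic rank of their Jacobian. Then the field $\R(x_1,\dots,x_k,e^{x_1},\dots,e^{x_k})$ has transcendence degree at least $k+\varrho$ over $\R$. If the $e^{x_j}$ are semialgebraic, they generate a field of transcendence degree $\varrho$, and so the $x_j$ are algebraically independent.

\begin{proposition}\label{prop:cosets}
Let $Q$ be a real polynomial on $\R^N$, $d\geq1$, and $\eps>0$. Consider the zeros $z$ of $Q$ such that $e^{z_1},\dots,e^{z_N}$ are algebraic, of degree at most $d$ and height $h\leq H$. For $H\geq1$ they lie in the union of $O(e^{\eps H})$ affine subspaces $z_0+U$, where $U$ is defined over $\Q$ and $Q$ vanishes identically on $z_0+U$.
\end{proposition}

\begin{proof}
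Call such affine subspaces special. Apply Pila's theorem to
\[
Z=\{a\in\R_{>0}^N:\ Q(\log a)=0\},
\]
and let $\phi(A_0)\subset Z$ be a block. After shrinking $A$ we may assume that $\phi(A)\subset\R^N_{>0}$. Decompose $A$ into finitely many connected, semialgebraic, analytic manifolds on which $\phi$ is analytic, and let $A'$ be one of them which meets $A_0$. The function $Q(\log\phi)$ vanishes on the non-empty open subset $A'\cap A_0$ of $A'$, and hence on $A'$.

Let $U$ be the smallest subspace defined over $\Q$ such that $\log\phi(A')$ lies in a translate $z_0+U$. Choose integral linear forms which restrict to a basis of $U^*$, and let $x_1,\dots,x_k$ be their compositions with $\log\phi$. These functions on $A'$ are linearly independent over $\Q$ modulo constants, and their exponentials are semialgebraic. By Ax's theorem $\log\phi(A')$ is Zariski dense in $z_0+U$. So $z_0+U$ is special.

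The logarithm of a block is thus contained in a finite union of special subspaces. A connected analytic manifold contained in such a union is contained in one of its members. Each block is a union of boundedly many connected analytic manifolds, and the assertion follows.
\end{proof}

We now consider two spaces $X_1$, $X_2$, and attach the indices $1$ and $2$ to the corresponding objects. The next lemma supplies the bounds needed in Proposition \ref{prop:cosets}.

\begin{lemma}\label{lem:height}
Suppose that $\Gamma$ is arithmetic, or that $X$ is compact and $\dim X\geq3$. Then for semisimple $\gamma\in\Gamma$ the numbers $e^{\alpha_j(\lambda(\gamma))}$ are algebraic, of bounded degree, and of height $O(1+\ell(\gamma))$.
\end{lemma}

\begin{proof}
These numbers are absolute values of eigenvalues of $\Ad\gamma$, so it suffices to prove the bounds for the eigenvalues. In the arithmetic case this is \eqref{eq:height}. In the other case, local rigidity shows that in a suitable basis of $\mathfrak g$ the matrices of $\Ad\Gamma$ have entries in a number field \cite[Chapters VI, VII]{Ra}. By compactness, $\gamma$ is conjugate to a word of length $O(1+\ell(\gamma))$ in a fixed finite set of generators. Estimating its operator norm at each place of the number field gives the bound on the height.
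\end{proof}

\begin{definition}
Let $m\geq1$ be an integer. A pair of semisimple elements $(\gamma_1,\gamma_2)\in\Gamma_1\times\Gamma_2$ is \emph{matched with ratio $m$} if there is a rational linear map $\Psi:\fa_1\to\fa_2$ such that
\[
\lambda(\gamma_2)=\Psi\lambda(\gamma_1),\qquad |\Psi x|_2=m|x|_1\quad\text{for all }x\in\fa_1.
\]
\end{definition}

The existence of a matched pair implies that the rank of $X_1$ is at most that of $X_2$. The following theorem takes the place of Schanuel's conjecture.

\begin{theorem}\label{thm:match}
Let $\Gamma_1$ be arithmetic, and let $\Gamma_2$ be as in Lemma \ref{lem:height}. Fix an integer $m\geq1$ and $\eps>0$. For $\tau\geq1$, let $\cS\subset\Gamma_1$ be a set of generic elements of length at most $\tau$ for which the spaces $\Lambda(\gamma)$ are pairwise distinct. Then all but $O(e^{\eps\tau})$ elements $\gamma_1\in\cS$ have the following property: for every semisimple $\gamma_2\in\Gamma_2$ with $\ell(\gamma_2)=m\ell(\gamma_1)$, the pair $(\gamma_1,\gamma_2)$ is matched with ratio $m$. The implied constant is independent of $\cS$ and $\tau$.
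\end{theorem}

\begin{proof}
Consider the quadratic form $Q(x,y)=m^2|x|_1^2-|y|_2^2$ on $\fa_1\oplus\fa_2$. By Lemma \ref{lem:height} and Proposition \ref{prop:cosets}, the points $(\lambda(\gamma_1),\lambda(\gamma_2))$ with $\gamma_1\in\cS$ and $\ell(\gamma_2)=m\ell(\gamma_1)$ lie in $O(e^{\eps\tau})$ special subspaces. Let $z_0+U$ be one of them. Then $Q$ vanishes on $U$ as well, so that the projection $U\to\fa_1$ is injective.

Suppose that this projection is onto. Then $U$ is the graph of a rational map $\Psi$ with $|\Psi x|_2=m|x|_1$. We may take $z_0=(0,y_0)$, and $Q(z_0)=0$ forces $y_0=0$. All pairs belonging to this subspace are therefore matched.

Suppose that the projection is not onto. Then some non-zero integral combination $\chi$ of the simple restricted roots of $\fa_1$ is constant on $z_0+U$. If $\gamma,\gamma'\in\cS$ both occur as first members of pairs in this subspace, we get
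\[
e^{\chi(\lambda(\gamma))}=e^{\chi(\lambda(\gamma'))}.
\]
By Lemma \ref{lem:generic} this number is a non-zero vector of $\Lambda(\gamma)\cap\Lambda(\gamma')$. Both Galois modules are irreducible, so they are equal, and $\gamma=\gamma'$. Thus each subspace of the second kind accounts for at most one element of $\cS$.
\end{proof}

\section{Comparison of the algebraic groups}

In this section both lattices are arithmetic, $F$ is a number field over which $\bG_1$ and $\bG_2$ split, and $\V$ is a finite set of primes. Let $I(\bG_i)$ be the list which consists of the absolute rank of $\bG_i$, the order of its absolute Weyl group, and its ranks over $\R$ and over $\Q_p$ for $p\in\V$.

\begin{proposition}\label{prop:tori}
Let $(\gamma_1,\gamma_2)$ be matched with ratio $m$, where $\gamma_1$ is $(F,\V)$-generic. Let $T_i\subset\bG_i$ be maximal $\Q$-tori containing $\gamma_i$.
\begin{itemize}
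\item[(a)] Each entry of $I(\bG_1)$ is at most the corresponding entry of $I(\bG_2)$.
\item[(b)] Suppose that $I(\bG_1)=I(\bG_2)$ and $s(X_1)=s(X_2)$. Then there is an isomorphism $f:\bG_1\to\bG_2$ over $\Qb$ which restricts to an isomorphism $T_1\to T_2$ over $\Q$, such that $f(\gamma_1)^m\gamma_2^{-1}$ has finite order. It induces a bijection between the simple factors of $G_1$ and $G_2$ which preserves the constants $\kappa_v$. The torus $T_2$ contains a maximal split torus of $\bG_2$ over $\R$, and over $\Q_p$ for $p\in\V$.
\end{itemize}
\end{proposition}

\begin{proof}
The map $\Psi$ is rational and injective, so $\Lambda(\gamma_1)^+=\Lambda(\gamma_2)^+$ by \eqref{eq:plus}. This space is non-zero and $\Lambda(\gamma_1)$ is irreducible. Hence
\[
V(T_1)\simeq\Lambda(\gamma_1)\subset\Lambda(\gamma_2),
\]
and $V(T_1)$ is a subquotient of $V(T_2)$. We obtain (a) by comparing the dimensions, the images of $\Gal(\Qb/F)$, and the dimensions of the spaces of vectors fixed by decomposition groups.

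Assume the hypotheses of (b). Evaluation then identifies both $V(T_1)$ and $V(T_2)$ with the Galois module $V=\Lambda(\gamma_1)=\Lambda(\gamma_2)$. So $T_1$ and $T_2$ have the same split rank at every place, which gives the last assertion. We now have two root systems $\Phi_1,\Phi_2\subset V$, both stable under the Galois group. The image of $\Gal(\Qb/F)$ equals $W_1$ and is contained in $W_2$, so that $W_1=W_2$. The reflections in a Weyl group are exactly the root reflections. Consequently
\[
\Phi_2=\{c(\alpha)\alpha:\ \alpha\in\Phi_1\}
\]
for a Galois invariant function $c:\Phi_1\to\Q_{>0}$, and the irreducible components of the two root systems correspond. The Killing forms $B_i(x)=\sum_{\alpha\in\Phi_i}\alpha(x)^2$ on the dual of $V$ are Galois invariant. They are proportional on each component, and the components are permuted transitively. Hence $B_2=qB_1$ for a constant $q>0$.

We next compare the metrics. The space $\fa=\Hom(V^+,\R)$ is the Lie algebra of the maximal $\R$-split subtorus of both $T_1$ and $T_2$. The logarithm of the hyperbolic part of both $\gamma_1$ and $\gamma_2$ is the element
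\[
\lambda_0\in\fa,\qquad\lambda_0(u)=\log|u|.
\]
Since $\lambda_0$ is injective on $V^+$, it lies in no proper rational subspace of $\fa$. Conjugation in $G_i$ gives a rational isomorphism $\iota_i:\fa\to\fa_i$ with $\iota_i\lambda_0=\lambda(\gamma_i)$. The rational map $\iota_2^{-1}\Psi\iota_1$ fixes $\lambda_0$, and is therefore the identity. So the two norms on $\fa$ satisfy $|\cdot|_2=m|\cdot|_1$.

The simple factors of $\bG_i(\R)^0$ correspond to the orbits $v$ of complex conjugation on the components of $\Phi_i$. We have $\fa=\bigoplus_v\fa_v$, and the factor $v$ is non-compact if and only if $\fa_v\neq0$. Its symmetric space has dimension
\[
d_v=\dim\fa_v+\tfrac12\#\{\alpha\in\Phi_i:\ \alpha|_{\fa_v}\neq0\},
\]
which does not depend on $i$. The relation between the norms reads $q\kappa_{2,v}=m^2\kappa_{1,v}$. By \eqref{eq:scal} this gives $s(X_2)=qm^{-2}s(X_1)$. We conclude that
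\begin{equation}\label{eq:square}
q=m^2,\qquad\kappa_{1,v}=\kappa_{2,v}\quad\text{for all non-compact }v.
\end{equation}

We claim that $c$ is constant. In the simply laced case the Galois group is transitive on $\Phi_1$, and there is nothing to prove. Otherwise $c$ takes a value $c_l$ on the long roots and a value $c_s$ on the short ones. Let $e\in\{2,3\}$ be the ratio of the squared root lengths. The Cartan integers of $\Phi_2$ include $-c_s/c_l$ and $-ec_l/c_s$, so that $c_s=c_l$ or $c_s=ec_l$. Suppose the latter. Let a component of $\Phi_1$ have $N_l$ long and $N_s$ short roots. Taking traces in $B_2=qB_1$ gives
\[
q=c_l^2\,\frac{eN_l+e^2N_s}{eN_l+N_s}.
\]
Modulo rational squares this is $3$ in type $G_2$, $2$ in type $F_4$, and $(2n-1)(2n+2)$ in types $B_n$ and $C_n$; compare \cite{GR}. For $n\geq2$ the last number lies strictly between $(2n)^2$ and $(2n+1)^2$. So $q$ is not a rational square, contrary to \eqref{eq:square}.

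Thus $c$ is constant, $c^2=q$, and $\Phi_2=m\Phi_1$. Since the groups are adjoint, their character lattices are the root lattices. The Galois equivariant map $m\alpha\mapsto\alpha$ therefore defines a $\Q$-isomorphism $T_1\to T_2$ which matches the roots. It extends to an isomorphism $f:\bG_1\to\bG_2$ over $\Qb$. By construction, every root takes a root of unity as its value at $f(\gamma_1)^m\gamma_2^{-1}$, so that this element has finite order.
\end{proof}

\begin{proposition}\label{prop:hasse}
Let $\V$ contain all primes at which $\bG_1$ or $\bG_2$ is not quasi-split, and suppose that $s(X_1)=s(X_2)$. Assume that each of $\Gamma_1\times\Gamma_2$ and $\Gamma_2\times\Gamma_1$ contains a matched pair whose first member is $(F,\V)$-generic. Then {\rm(C1)}, {\rm(C2)} and {\rm(C3)} hold.
\end{proposition}

\begin{proof}
Proposition \ref{prop:tori}(a), applied in both directions, gives $I(\bG_1)=I(\bG_2)$. Let $f$, $T_1$, $T_2$ be as in part (b). For $\omega\in\Gal(\Qb/\Q)$ the automorphism $f^{-1}\circ{}^\omega\! f$ is the identity on $T_1$, and hence is conjugation by an element of $T_1(\Qb)$. So $\bG_2$ is the inner twist of $\bG_1$ by a class $\xi\in H^1(\Q,T_1)$. We examine the image of $\xi$ in $H^1(E,\bG_1)$ for each completion $E$ of $\Q$.

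If $E=\Q_p$ with $p\notin\V$, both groups are quasi-split over $E$. For a quasi-split adjoint group, only the trivial class has a quasi-split twist. So the image of $\xi$ is trivial.

Let $E=\R$, or $E=\Q_p$ with $p\in\V$. Let $S_i\subset T_i$ be the maximal $E$-split subtorus, $M_i$ its centralizer in $\bG_i$, and $Z_i$ the center of $M_i$. Then $S_i$ is a maximal $E$-split torus of $\bG_i$, and $f(S_1)=S_2$. Hence the Tits indices agree, which completes the proof of (C2). The groups $M_i/Z_i$ are adjoint and anisotropic, and $M_2/Z_2$ is the twist of $M_1/Z_1$ by the image $\bar\xi$ of $\xi$. Since $\bG_1$ is adjoint, the simple roots outside $M_1$ give a basis of the character group of $Z_1$ which the Galois group permutes. So $H^1(E,Z_1)=0$. If $\bar\xi$ is trivial, it follows that $\xi$ becomes trivial in $H^1(E,M_1)$, and thus in $H^1(E,\bG_1)$.

For $E=\R$ the class $\bar\xi$ is trivial, because a non-trivial inner twist of a compact adjoint group is non-compact. So $f$ can be modified by an inner automorphism to an isomorphism over $\R$. This isomorphism matches the simple factors as $f$ does, and therefore preserves the constants $\kappa_v$. This proves (C1).

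Now exclude the types listed in (C3), and let $E=\Q_p$. For the remaining types, Tits's tables \cite{Ti} show that the anisotropic kernel over a $p$-adic field has only components of type $A_1$. So $M_1/Z_1$ is a product of groups $\Res_{E'/E}\mathrm{PGL}_1(\mathcal D)$, where $\mathcal D$ is the quaternion division algebra over a finite extension $E'$. The set $H^1(E',\mathrm{PGL}_1(\mathcal D))$ has two elements, and the non-trivial one twists the group into its split form. Since $M_2/Z_2$ is anisotropic, $\bar\xi$ is trivial.

The image of $\xi$ in $H^1(\Q,\bG_1)$ is now trivial at all places. By the Hasse principle for adjoint groups \cite[Theorem 6.22]{PlR} it is trivial. So $f$ can be modified by an inner automorphism to an isomorphism over $\Q$. As before, this isomorphism induces an isometry $\widetilde X_1\to\widetilde X_2$. It carries $\Gamma_1$ to a group commensurable with $\Gamma_2$, which proves (C3).
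\end{proof}

We arrive at the first rigidity statement.

\begin{theorem}\label{thm:length}
Let $X_1$, $X_2$ be irreducible, arithmetic, locally symmetric spaces of finite volume with the same scalar curvature. Suppose that for some integer $m\geq1$
\[
m\,L(X_1)\subset L(X_2),\qquad m\,L(X_2)\subset L(X_1).
\]
Then {\rm(C1)}, {\rm(C2)} and {\rm(C3)} hold.
\end{theorem}

\begin{proof}
Choose $F$ and $\V$ as in Proposition \ref{prop:hasse}. Take the set $\cS\subset\Gamma_1$ given by Proposition \ref{prop:many} for large $\tau$. By hypothesis, for each $\gamma_1\in\cS$ there is a semisimple $\gamma_2\in\Gamma_2$ with $\ell(\gamma_2)=m\ell(\gamma_1)$. By Theorem \ref{thm:match} with $\eps<\delta$, one of these pairs is matched. The same holds with the roles of $X_1$ and $X_2$ reversed, and Proposition \ref{prop:hasse} applies.
\end{proof}

Conversely, spaces with isometric finite covers satisfy the hypotheses of the theorem. Outside the excluded types these hypotheses therefore characterize commensurability.

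\section{Homogeneous vector bundles and isospectrality}

For a non-trivial representation $\sigma$, the contributions of different closed geodesics of the same length may cancel in $w_\sigma$. We show that many generic lengths survive.

Let $X$ be compact and arithmetic, and let $\widetilde\bG\to\bG$ be the simply connected cover. The torsion elements of $\bG(\Q)$ have bounded order. So there is an integer $N_0$ such that all their preimages in $\widetilde\bG(\Qb)$ have order dividing $N_0$. Call a number field $F$ \emph{large} for $\Gamma$ if it splits $\bG$, contains the $N_0$-th roots of unity, and every element of $\Gamma$ has a preimage in $\widetilde\bG(F)$. Such fields exist because $\Gamma$ is finitely generated, and finite extensions of large fields are large.

\begin{proposition}\label{prop:audible}
Let $F$ be large for $\Gamma$, $\V$ a finite set of primes, and $\sigma\neq0$. There is a $\delta>0$ such that for all large $\tau$ the group $\Gamma$ contains a set of at least $e^{\delta\tau}$ generic elements $\gamma$ with the following properties: the spaces $\Lambda(\gamma)$ are pairwise distinct, $\ell(\gamma)\leq\tau$, and $\ell(\gamma)$ lies in the singular support of $w_\sigma$.
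\end{proposition}

\begin{proof}
The adjoint representation of $K$ on $\mathfrak g$ is faithful and orthogonal. So there is an $\eta>0$ such that $\operatorname{Re}\tr\sigma(k)>0$ whenever $k\in K$ and all eigenvalues of $\Ad k$ are within $\eta$ of $1$. By Dirichlet's box principle there is a $j_0$ such that every semisimple $\gamma\in\Gamma$ has a power $\gamma^j$, $1\leq j\leq j_0$, all of whose eigenvalues $u$ satisfy
\begin{equation}\label{eq:arg}
\big|\,u/|u|-1\,\big|<\eta.
\end{equation}
Apply Proposition \ref{prop:many} with $\tau/j_0$ in place of $\tau$, and replace each element by such a power. By Lemma \ref{lem:generic} we obtain exponentially many generic elements of length at most $\tau$ which satisfy \eqref{eq:arg} and have distinct spaces $\Lambda(\gamma)$. Now apply Theorem \ref{thm:match} with $\Gamma_1=\Gamma_2=\Gamma$ and $m=1$, and discard the exceptional elements. Exponentially many elements remain.

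Let $\gamma$ be one of them, and let $\gamma'\in\Gamma$ have the same length. The pair $(\gamma,\gamma')$ is matched, and the hypotheses of Proposition \ref{prop:tori}(b) hold trivially. So there are maximal tori $T\ni\gamma$ and $T'\ni\gamma'$, and a $\Q$-isomorphism $f:T\to T'$ matching the roots, such that
\[
\zeta=\gamma^{-1}f^{-1}(\gamma')\in T(\Q)
\]
has finite order. We claim that $\zeta=1$.

The map $f$ identifies the weight lattices, and so lifts to a $\Q$-isomorphism between the preimages $\widetilde T,\widetilde T'$ of the two tori in $\widetilde\bG$. Since $F$ is large, $\zeta$ has a preimage $\tilde\zeta\in\widetilde T(F)$, and $\chi(\tilde\zeta)\in F$ for every character $\chi$ of $\widetilde T$. For $\omega\in\Gal(\Qb/F)$ we get
\[
(\omega\chi)(\tilde\zeta)=\omega\big(\chi(\tilde\zeta)\big)=\chi(\tilde\zeta).
\]
By (G2) we may choose $\omega$ to act as the reflection in a simple root $\alpha$. If $\chi$ is the corresponding fundamental weight, then $\omega\chi=\chi-\alpha$, so that $\alpha(\tilde\zeta)=1$. This holds for all simple roots, and $\zeta=1$ because $\bG$ is adjoint.

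It follows that $\Ad\gamma'$ and $\Ad\gamma$ have the same eigenvalues. The eigenvalues of $\Ad k_{\gamma'}$ on $\mathfrak g$ are therefore among the numbers $u/|u|$ in \eqref{eq:arg}, and $\operatorname{Re}\tr\sigma(k_{\gamma'})>0$. Since $\gamma'$ was an arbitrary element of length $\ell(\gamma)$, Lemma \ref{lem:wave} shows that $w_\sigma$ is singular at $\ell(\gamma)$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:heat}
For $i=1,2$ let $G_i$ be a connected, real, semisimple Lie group with trivial center and without compact factors, and $\Gamma_i\subset G_i$ an irreducible, torsion-free, uniform lattice. Endow $X_i=\Gamma_i\backslash G_i/K_i$ with any metric induced by a $G_i$-invariant one, and let $\sigma_i$ be a non-zero, finite-dimensional, unitary representation of $K_i$. Assume that $X_1$ has rank at least two, or that both lattices are arithmetic. If
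\[
\tr e^{-t\Delta_{\sigma_1}}=\tr e^{-t\Delta_{\sigma_2}}\qquad\text{for all }t>0,
\]
then both lattices are arithmetic, and {\rm(C1)}, {\rm(C2)} and {\rm(C3)} hold.
\end{theorem}

\begin{proof}
We have $w_{\sigma_1}=w_{\sigma_2}$, and by \eqref{eq:heat} the two spaces have the same dimension and scalar curvature. The lattice $\Gamma_1$ is arithmetic in either case. The lattice $\Gamma_2$ satisfies the hypothesis of Lemma \ref{lem:height}, since a space of rank at least two has dimension at least four.

Let $F$ be large for $\Gamma_1$, let $\V$ be any finite set of primes, and take the set given by Proposition \ref{prop:audible}. The lengths of its elements lie in the singular support of $w_{\sigma_2}$, and hence in $L(X_2)$ by Lemma \ref{lem:wave}. For large $\tau$, Theorem \ref{thm:match} yields a matched pair in $\Gamma_1\times\Gamma_2$ whose first member is $(F,\V)$-generic. In particular, the rank of $X_2$ is at least that of $X_1$. So $\Gamma_2$ is arithmetic in either case.

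Now choose $F$ large for both lattices, and $\V$ as in Proposition \ref{prop:hasse}. The preceding argument applies in both directions, and that proposition completes the proof.
\end{proof}

For the Laplace-Beltrami operator, the fundamental groups need not lie in the identity components of the isometry groups. Here we call a compact locally symmetric manifold irreducible if none of its finite covers is a Riemannian product.

\begin{corollary}
Let $Y_1$, $Y_2$ be compact, irreducible, locally symmetric manifolds of non-compact type, with $Y_1$ of rank at least two. If their Laplace-Beltrami operators are isospectral, then $Y_1$ and $Y_2$ are locally isometric. They are commensurable unless their type is $A_n$ $(n\geq2)$, $D_{2n+1}$ $(n\geq2)$, or $E_6$.
\end{corollary}

\begin{proof}
Isospectral, compact, locally symmetric spaces of non-positive curvature have the same set of lengths of closed geodesics \cite[Theorem 10.1]{PR09}. They also have the same dimension and scalar curvature. Each $Y_i$ has a finite normal cover $X_i=\Gamma_i\backslash G_i/K_i$ with $\Gamma_i\subset G_i$. If $m$ is a common multiple of the two degrees, then $mL(X_1)\subset L(X_2)$ and $mL(X_2)\subset L(X_1)$. By Proposition \ref{prop:many} and Theorem \ref{thm:match}, the space $X_2$ has rank at least two, and so is arithmetic. Now apply Theorem \ref{thm:length}.
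\end{proof}

\begin{remark}
Adding a self-adjoint bundle endomorphism to $\Delta_\sigma$ does not change the coefficient $u_0$ in the proof of Lemma \ref{lem:wave}. If both metrics are given by the Killing forms, then $s(X_i)=-\dim X_i/2$, and the second term of \eqref{eq:heat} is not needed. For these metrics Theorem \ref{thm:heat} therefore holds also for the Hodge Laplacians on forms of any one degree.
\end{remark}

\begin{remark}
The exclusion of type $A_n$ in (C3) is necessary by \cite{LSV}. We do not know whether isospectral, non-commensurable spaces of types $D_{2n+1}$ and $E_6$ exist. Prasad and Rapinchuk also treat, under Schanuel's conjecture, the weaker hypothesis $\Q\cdot L(X_1)=\Q\cdot L(X_2)$. Our method does not reach this case, because the counting argument needs control of the rational factors.
\end{remark}

\end{document}
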